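\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\D}{\mathbb D}
\newcommand{\J}{\mathbb J}\newcommand{\Ap}{\mathbb A^{\infty,p}}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}\newcommand{\fX}{\mathfrak X}\newcommand{\fK}{\mathfrak K}
\newcommand{\fe}{\mathfrak e}\newcommand{\bx}{\mathbf x}
\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\Kt}{\mathrm{Kt}}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\der}{\mathrm{der}}\newcommand{\ab}{\mathrm{ab}}
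\newcommand{\ST}{\mathrm{ST}_{\mathrm{ell}}}\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\obs}{obs}\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The stable trace formula for Igusa varieties at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the stable trace formula for the Igusa varieties of any Shimura datum of abelian type at any prime $p$. Bertoloni Meli and Shin obtained the formula for groups quasi-split at $p$, conditionally on a point counting conjecture. We remove both assumptions. Our stabilization applies to all Shimura data.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Since the work of Harris and Taylor \cite{HT}, Igusa varieties have been a basic tool for studying the cohomology of Shimura varieties at a prime $p$. As in \cite{BMS}, one can separate three tasks in computing their own cohomology.
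\begin{enumerate}
\item[Step 1.] Express traces of Hecke operators as sums of orbital integrals.
\item[Step 2.] Rewrite these sums as stable distributions on endoscopic groups.
\item[Step 3.] Interpret the stable distributions spectrally.
\end{enumerate}
At unramified primes, Step 1 is due to Shin \cite{Shi09} for PEL types A and C, and to Mack-Crane and Shin \cite{MC} for Hodge type. Step 2 was carried out for PEL data in \cite{Shi10}. Bertoloni Meli and Shin \cite[Thm.~4.4.2]{BMS} extended it to all Shimura data whose group is quasi-split at $p$, taking the outcome of Step 1 as a hypothesis \cite[Conj.~3.3.5]{BMS}. They leave the non-quasi-split case open.

This paper completes Steps 1 and 2 for all Shimura data of abelian type. There is no condition on the prime, on the group at that prime, on the derived group, or on the center.

\subsection{Igusa varieties}\label{ss:intro}

Let $(G,X)$ be a Shimura datum with center $Z$ and Hodge cocharacter $\mu$, and let $p$ be a prime. Fix a class in $B(G_{\Q_p},\mu^{-1})$ and a decent representative $b$, so that $b\sigma(b)\cdots\sigma^{r-1}(b)=(r\nu_b)(p)$ for a fixed sufficiently divisible $r$. Put
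$$\J=G(\Ap)\times J_b(\Q_p).$$
Let $\xi$ be an irreducible algebraic representation of $G_\C$ which is trivial on the anti-cuspidal part of $Z$, as in \cite[\S3.1]{BMS}.

For $(G,X)$ of abelian type, the Igusa variety $\Ig_b$ is the perfect scheme underlying the fiber at $b$ of the Igusa stack of \cite{DHKZ2}; see \S\ref{ss:setup}. For Hodge type it is the usual perfect Igusa variety \cite{CS,HK,DHKZ1}. We study the virtual representation of $\J$
$$[H_c]_{b,\xi}=\sum_i(-1)^i\varinjlim_K H^i_c(\Ig_b/K,\mathcal L_\xi).$$

Let $\phi=\phi^{\infty,p}\phi_p\in C_c^\infty(\J)$ be bi-invariant under a sufficiently small compact open subgroup $K=\prod_vK_v$. Give $\fX^\infty=K\cap Z(\A^\infty)$ volume one, and put $\fX=\fX^\infty Z(\R)$ and $\fX_\Q=\fX\cap Z(\Q)$. An element of $J_b(\Q_p)$ is \emph{acceptable} if its eigenvalues on the positive weight spaces of $\nu_b$ in $\mathrm{Lie}\,G$ have absolute value less than $1$. We call $\phi$ acceptable if $\phi_p$ is supported on such elements. For $j\in r\Z$ let $\phi^{(j)}(g)=\phi((j\nu_b)(p)^{-1}g)$. This function is acceptable for large $j$.

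\subsection{The main theorem}

Fix a $z$-extension $\tilde G$ of $G$. For an elliptic endoscopic datum $\fe$ with group $H$, let $\tilde H$ be the induced extension of $H$, and put $\iota(\fe)=\tau(G)\tau(H)^{-1}|\mathrm{Out}(\fe)|^{-1}$. The stable elliptic distribution $\ST^{\tilde H}$ is recalled in \S\ref{ss:final}.

\begin{thm}\label{thm:main}
Let $(G,X)$ be of abelian type, and let $p,b,\xi,\phi$ be as above. For all sufficiently large $j\in r\Z$,
$$\tr\big(\phi^{(j)}\,\big|\,[H_c]_{b,\xi}\big)=\sum_{\fe}\iota(\fe)\,\ST^{\tilde H}(f^{\fe}).$$
The sum is over isomorphism classes of elliptic endoscopic data, and $f^\fe$ is constructed from $\phi^{(j)}$ and $\xi$ in \S\S\ref{ss:away}--\ref{ss:atp}.
\end{thm}

The functions $f^\fe$ are of the same kind as in \cite{BMS}. They are Langlands--Shelstad transfers away from $p$ and $\infty$, Kottwitz's functions at $\infty$, and sums of ascents of transfers at $p$.

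To separate the two steps, we use torsors on the global Kottwitz gerbe (\S\ref{ss:gerbe}). For any Shimura datum, let $\cI_b$ be the set of isomorphism classes of $G$-torsors $x$ on this gerbe such that
\begin{itemize}
\item $x_v$ is trivial for $v\neq p,\infty$, while $x_p\cong b$ and $x_\infty\cong b(h)$ for $h\in X$;
\item $\kappa(x)=\kappa_X:=\mu\otimes([\infty]-[p])$.
\end{itemize}
Let $I_x$ be the automorphism group of $x$. Localization embeds $I_x(\Q)$ in $\J$, uniquely up to conjugacy. For acceptable $\phi$ set
\begin{equation}\label{eq:T}
T(\phi)=\sum_{x\in\cI_b}\ \int_{I_x(\Q)\fX^\infty\backslash\J}\ \sum_{\delta\in I_x(\Q)/\fX_\Q}\phi(g^{-1}\delta g)\tr\xi(\delta)\,dg .
\end{equation}
This is a finite combination of orbital integrals (\S\ref{ss:initial}). Theorem \ref{thm:main} follows from the next two results.

\begin{thm}\label{thm:count}
If $(G,X)$ is of abelian type, then $\tr(\phi^{(j)}|[H_c]_{b,\xi})=T(\phi^{(j)})$ for all sufficiently large $j\in r\Z$.
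\end{thm}

\begin{thm}\label{thm:stab}
For every Shimura datum, every prime $p$ and every acceptable $\phi$, we have $T(\phi)=\sum_\fe\iota(\fe)\ST^{\tilde H}(f^\fe)$, with $f^\fe$ constructed from $\phi$ and $\xi$.
\end{thm}

We do not prove Theorem \ref{thm:count} beyond abelian type, and we do not discuss Step 3.

\begin{rem}
The formula conjectured in \cite{BMS} is a sum over stable classes in $G(\Q)$. No such sum can be correct in general. Let $G$ be the unit group of an indefinite quaternion algebra over $\Q$ ramified at $p$. Then $J_b=\mathrm{GL}_2$, and $I_x$ is the unit group of a definite quaternion algebra split at $p$. An element generating a field split at $p$ contributes to \eqref{eq:T} but has no conjugate in $G(\Q)$. For the same reason, Chi and Haines \cite{CH} use classes in an auxiliary inner form to count points on simple Shimura varieties.
\end{rem}

\subsection{Sketch of proof}

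Theorem \ref{thm:count} rests on a description of the points of $\Ig_b$ in the style of Langlands and Rapoport \cite{LR}. The usual arguments lift each isogeny class to a special point, and this can be impossible when $G_{\Q_p}$ is not quasi-split. We follow instead Milne's plan of reducing motives modulo $p$. The plan is now available because his rationality conjecture has been proved \cite{OAI}; see also \cite{Mil26}. The functoriality of Igusa stacks \cite{Kim1} lets us compare reduction of motives with reduction to $\Ig_b$. To reach every $x\in\cI_b$, we lift it to a special point after restriction of scalars from a totally real field, change the Hodge filtration, and descend. A non-cuspidal center introduces an adelic twist, which we show to have no effect on \eqref{eq:T}.

For Theorem \ref{thm:stab} we index the terms by stable classes in the quasi-split inner form $G^*$. Torsors under $G$ become cochains in $G^*$ with a fixed central coboundary, and two such cochains have a relative Kottwitz invariant. This invariant yields both the global obstruction and the normalization of transfer factors. It requires no element of $G(\Q)$.

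Several ideas are borrowed. The realization of motives on the Kottwitz gerbe goes back to \cite{LR,Sch}. Restriction of scalars is the device of Piatetski-Shapiro, used modulo $p$ in \cite{vHS,OAI}. The special points are constructed as in \cite{LR,KMPS}, the group $G_2$ below is Lovering's \cite{Lov}, and harmless adelic twists already appear in \cite{KSZ}. Our transfer factors are a twisted form of the isocrystal normalization \cite{Kal,BM}. The use of ascents comes from \cite{Shi10,BMS}.

\subsection{A guide for the reader}

Theorem \ref{thm:count} is proved in \S\ref{s:igusa}. Its recent external inputs are stated as Theorems \ref{thm:rat} and \ref{thm:igs}. Theorem \ref{thm:stab} is proved in \S\ref{s:stab}, which uses only \S\S\ref{ss:gerbe}--\ref{ss:twisted} and can be read first.

\subsection{Notation and conventions}

Let $k=\overline{\mathbb F}_p$, let $L$ be an algebraic closure of $\breve\Q_p$, and let $C$ be the completion of $L$. Fix $\ell\ne p$ and isomorphisms $L\cong\C\cong\Qb_\ell$. These determine places $[\infty]$ and $[p]$ of $\Qb\subset\C$. We write $\Gamma$ and $\Gamma_v$ for the absolute Galois groups of $\Q$ and $\Q_v$, and $\mathbb S$ for the Deligne torus. The closure of $Z(\Q)$ in $Z(\A^\infty)$ is $Z(\Q)^-$. Reductive groups are connected.

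\section{Preliminaries}

\subsection{The Kottwitz gerbe}\label{ss:gerbe}

For $F=\Q$ or $\Q_v$, Kottwitz \cite{Kot14} defines a Galois gerbe $\cE_F$ banded by a protorus $\D_F$. Here $X^*(\D_\Q)=\varinjlim_M\Z[V_M]_0$, where $\Z[V_M]_0$ consists of the degree zero combinations of places of a Galois number field $M$. Let $\Kt_F$ be the category of representations of $\cE_F$; for $F=\Q_p$ it is the category of isocrystals.

A \emph{$U$-torsor on $\cE_F$} is an algebraic cocycle $x:\cE_F\to U(\overline F)$, or equivalently an exact tensor functor $\mathrm{Rep}\,U\to\Kt_F$. The isomorphism classes form the set $B(F,U)$. The restriction $\nu_x$ of $x$ to $\D_F$ is its Newton homomorphism. We call $x$ \emph{basic} if $\nu_x$ is central. If $\nu_x$ is trivial, $x$ is an ordinary torsor over $F$. The isomorphisms $x\to x'$ form an $F$-scheme whose geometric points are the elements conjugating $\nu_x$ to $\nu_{x'}$.

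For a Galois module $\Lambda$ split by $M$, put $A(\Lambda)=(\Lambda\otimes\Z[V_M]_0)_\Gamma$ and $A_v(\Lambda)=\Lambda_{\Gamma_v}$. These functors are right exact, and there is an exact sequence
\begin{equation}\label{eq:A}
A(\Lambda)\to\textstyle\bigoplus_vA_v(\Lambda)\to\Lambda_\Gamma\to0 .
\end{equation}
For reductive $U$ write $A(U)=A(\pi_1U)$ and $A_v(U)=A_v(\pi_1U)$. We use the following facts from \cite[\S\S10--15]{Kot14}; for (K4) see also \cite{BM}.
\begin{enumerate}
\item[(K1)] There are functorial maps $\kappa:B(\Q,U)\to A(U)$ and $\kappa:B(\Q_v,U)\to A_v(U)$, compatible with localization and bijective for tori. If $y$ is a torsor under a reductive subgroup of $I_x$, then $\kappa(yx)=\kappa(y)+\kappa(x)$. (This last formula reduces to tori by a $z$-extension.)
\item[(K2)] For finite $v$, the map $\kappa$ is bijective on basic classes. A global torsor is basic if it is locally basic, and
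$$B(\Q,U)_{\rm bas}=A(U)\times_{A_\infty(U)}B(\R,U)_{\rm bas}.$$
In particular the kernel of $A(U)\to\bigoplus_vA_v(U)$ is $\ker^1(\Q,U)$.
\item[(K3)] If $\tilde U$ is a central extension of $U$ by a torus $Z_1$, then $B(F,U)=B(F,\tilde U)/B(F,Z_1)$.
\item[(K4)] The localization maps can be chosen so that each global algebraic cochain is unramified and integral at almost all places. Thus a torsor $x$ whose Newton homomorphism is trivial away from $p,\infty$ gives a torsor $x^{\infty,p}$ over $\Ap$.
\end{enumerate}

For $h:\mathbb S\to U$ over $\R$, let $b(h)$ be the image of the $\mathbb S$-torsor whose invariant is the tautological cocharacter. Thus $\kappa(b(h))=\mu_h$. For $h\in X$ this torsor is basic. Its automorphism group $J_\infty$ is the inner twist of $G_\R$ by $h(i)$, so it is anisotropic modulo the center.

\begin{lem}\label{lem:real}
Let $B$ be an ordinary $G$-torsor over $\R$, and let $h':\mathbb S\to\Aut(B)$ have cocharacter conjugate to $\mu$. If $b(h')B\cong b(h)$ with $h\in X$, then some trivialization of $B$ carries $h'$ to $h$.
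\end{lem}
\begin{proof}
As $\mathbb S$ is commutative, $h$ and $h'$ both act on the twisted torsor. They give homomorphisms $\mathbb S\to J_\infty$ with conjugate cocharacters. All maximal tori of $J_\infty$ are conjugate under $J_\infty(\R)$, and their Weyl groups are realized in $J_\infty(\R)$. Hence we can change the isomorphism so that the two homomorphisms agree. Now twist both sides by the inverse $\mathbb S$-torsor.
\end{proof}

\subsection{Twisted cocycles}\label{ss:twisted}

In this subsection $G_\der$ is simply connected, with center $Z_0$. Identify $G$ over $\Qb$ with its quasi-split inner form $G^*$, so that $\sigma\in\Gamma$ acts on $G$ by $\mathrm{Ad}(u_\sigma)\circ\sigma$ for a cochain $u$ in $G^*_\der$. Its coboundary $\zeta$ is a $2$-cocycle in $Z_0$.

Let $U$ be a reductive group with $Z_0$ in its center. A \emph{$\zeta$-cocycle} in $U$ is an algebraic cochain $c:\cE_F\to U(\overline F)$ with $c_w\,w(c_{w'})=\zeta_{w,w'}c_{ww'}$. Equivalence and basicness are defined as for cocycles, and $B_\zeta(F,U)$ is the set of classes. If $c$ is basic and $U^c$ is the inner twist of $U$ by $c$, then $y\mapsto yc$ identifies $B(F,U^c)$ with $B_\zeta(F,U)$. In particular $x\mapsto xu$ identifies $G$-torsors with $\zeta$-cocycles in $G^*$.

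\subsubsection{Relative invariants}
The finite module $Q=\pi_1(U/Z_0)/\pi_1(U)$ depends only on $Z_0$. Let $U'$ and $H$ be two more such groups, and suppose given equivariant maps over $Q$
$$\pi_1(U/Z_0)\to\pi_1(H/Z_0)\leftarrow\pi_1(U'/Z_0).$$
For $\zeta$-cocycles $c$ in $U$ and $c'$ in $U'$, the pair $(c,c')$ is a cocycle in the quotient of $U\times U'$ by the diagonal $Z_0$. The fundamental group of that quotient is $\pi_1(U/Z_0)\times_Q\pi_1(U'/Z_0)$, and subtraction maps it to $\pi_1(H)$. Define $d_H(c,c')$, in $A(H)$ or $A_v(H)$, as the image of $\kappa(c,c')$.

This construction commutes with localization and is functorial in $U,U',H$. It satisfies
\begin{equation}\label{eq:d}
d_H(c,c'')=d_H(c,c')+d_H(c',c''),\qquad d_U(yc,c)=\kappa(y).
\end{equation}
For the first formula apply $\kappa$ to the triple $(c,c',c'')$. The second follows from (K1), since $(yc,c)=(y,1)(c,c)$ and $d_U(c,c)=0$.

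\begin{lem}\label{lem:exist}
\begin{enumerate}
\item Every $\Q$-torus $T\supset Z_0$ carries a global $\zeta$-cocycle.
\item If $U$ is defined over $\Q$ and $U_\R$ has an elliptic maximal torus, then $U$ carries a basic global $\zeta$-cocycle.
\item Given finitely many global $\zeta$-cocycles, for almost all $v$ their localizations are equivalent, by integral elements, to one and the same cochain in $Z_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Pushing out the class of $\cE_\Q$ gives a map $\Hom(\D_\Q,T)\to H^2(\Q,T)$. It is surjective by the Tate--Nakayama isomorphism
$$\widehat H^0(M/\Q,X_*(T)\otimes\Z[V_M]_0)\cong H^2(M/\Q,T(M)).$$
So $\zeta$ is the coboundary of an algebraic cochain on $\cE_\Q$.

(2) Let $\Sigma\ni p,\infty$ be a finite set outside which $\zeta$ is locally trivial. Choose a maximal torus $T\subset U$ elliptic at all places of $\Sigma$, and a $\zeta$-cocycle $t$ in $T$. For $v\notin\Sigma$ the Newton homomorphism of $t_v$ is that of a $T$-torsor $y_v$, which we take trivial for almost all $v$. By \eqref{eq:A} there is a global $T$-torsor $y$ with these localizations, since no condition is imposed at $p$. The Newton homomorphism of $y^{-1}t$ is trivial outside $\Sigma$, and it is central on $\Sigma$ by ellipticity.

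(3) For almost all $v$ everything is unramified and integral by (K4), and $\zeta$ is the coboundary of an unramified cochain $z$ in $Z_0$. Apply Lang's theorem to the cocycles $cz^{-1}$.
\end{proof}

\subsection{Crystalline representations}\label{ss:crys}

A \emph{germ} is a continuous homomorphism $\rho$ from an open subgroup of $\mathrm{Gal}(L/\breve\Q_p)$ to $G(\Q_p)$, taken up to restriction to smaller open subgroups. We consider crystalline germs of type $\mu$, with signs chosen so that Tate modules have type $\mu$ in the Siegel case. Such a germ has a $G$-isocrystal $D(\rho)$, with a Hodge filtration over $L$. The theorems of Colmez--Fontaine, Fontaine--Rapoport and Wintenberger give the following \cite[Chs.~IX, XI]{DOR}.
\begin{itemize}
\item The classes of the $D(\rho)$ are exactly the elements of $B(G_{\Q_p},\mu^{-1})$.
\item A filtration of type $\mu$ on such an isocrystal comes from a germ if and only if it is weakly admissible. This can be tested in $G_\ad$.
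\item Every filtered isomorphism $D(\rho)\to D(\rho')$ is $D(g)$ for a unique $g\in G(\Q_p)$ conjugating $\rho$ to $\rho'$.
\end{itemize}

\subsection{Reduction of abelian motives}\label{ss:motives}

Let $\mathbf A$ be the Tannakian category of rational Hodge structures generated by the abelian varieties over $\C\cong L$ with good reduction. Write $\Omega$ for its group and $h_\Omega:\mathbb S\to\Omega_\R$ for its Hodge homomorphism. Since Hodge classes are absolutely Hodge, the Tate modules define a crystalline germ $\rho_\Omega$ in each algebraic quotient of $\Omega$.

\begin{thm}[\cite{OAI,Mil09}]\label{thm:rat}
The algebras of Tate classes on abelian varieties over $k$ have $\Q$-structures, common to $\Ap$-adic and crystalline cohomology, with the following properties. They are stable under pullback and pushforward. They contain the divisor classes and the specializations of all Hodge classes on abelian varieties over $\Qb$ with good reduction. They satisfy the Hodge standard conjecture. The resulting category $\mathbf M$ of motives is a polarized Tannakian category, banded by the Weil number protorus $P$.
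\end{thm}

Milne deduced the existence of this theory from his rationality conjecture \cite[Thm.~4.5]{Mil09}; for its positivity see \cite[\S4]{Mil09} and \cite{Mil02}. The conjecture, and the assertion about Hodge classes in the non-CM case, are proved in \cite[Thm.~1.1 and \S1.1]{OAI}.

\begin{prop}\label{prop:red}
There is an $\Omega$-torsor $\bx$ on $\cE_\Q$, with a trivialization of $\bx^{\infty,p}$ and an isomorphism $\bx_p\cong D(\rho_\Omega)$, such that $\bx_\infty\cong b(h_\Omega)$ in every algebraic quotient. For abelian varieties $A,A'$ with good reduction,
$$\Hom(\bx(H_1A),\bx(H_1A'))=\Hom(A_k,A'_k)\otimes\Q,$$
compatibly with reduction and with the \'etale and crystalline realizations.
\end{prop}
\begin{proof}
An abelian variety over $L$ with good reduction gives an integral point on a normal model of the Shimura variety of its Mumford--Tate group. Its reduction also lifts to a $\Qb$-point, and the specialized tensors do not depend on the lift \cite[Prop.~1.3.7]{KMPS}. So Theorem \ref{thm:rat} gives a tensor functor $\mathbf A\to\mathbf M$. The polarization of $\mathbf M$ defines a tensor functor $\mathbf M\to\Kt_\R$ \cite[Thm.~5.20]{DM}. Reduction preserves polarizations of abelian varieties, so the uniqueness in that theorem identifies the composite with $b(h_\Omega)$.

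We now find a tensor functor $\mathbf M\to\Kt_\Q$ which localizes to the \'etale, crystalline and real realizations. Let $M$ run over the Galois CM fields containing an imaginary quadratic field split at $p$, and let $d$ be the local degree of $M$ at $p$. Then $P=\varprojlim P^M$, where $X^*(P^M)$ consists of the families of integers $((f_v)_{v|p},m)$ with $f_v+f_{\bar v}=dm$ \cite[\S2]{Mil94}. Here $f_v/d$ is the slope and $m$ the weight. The injections
$$(f,m)\longmapsto\textstyle\sum_{v|p}f_v[v]-m\sum_{v|\infty}[v]$$
define a surjection $\D_\Q\to P$.

At level $M$, the tensor functors inducing this map of bands form a gerbe over $\Q$ banded by $P^M$. The three realizations give an object of it over $\A$. We seek a rational object together with an isomorphism to this adelic one. The obstruction lies in $H^1(\A/\Q,P^M)$, the torsion subgroup of
$$X_*(P^M)_\Gamma=\langle e,w\mid 2e=dw\rangle .$$
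An extension of $M$ of local degree $d'$ induces $e\mapsto d'e$ and $w\mapsto w$, which kills the torsion when $d'$ is even. The obstructions are compatible, so they all vanish.

The solutions have no automorphisms and form a torsor under $H^0(\A/\Q,P^M)$. This group is the product of a compact group with the factor $\R_{>0}$ coming from the weight. Hence the inverse limit of the sets of solutions is nonempty. The resulting functor is fully faithful because $\D_\Q\to P$ is surjective. The last assertion then follows from Tate's theorem on homomorphisms.
\end{proof}

\subsubsection{Enlarging the center}\label{sss:enlarge}
Let $E\subset\Qb$ be a Galois number field containing an imaginary quadratic field. Put $R=\Res_{E/\Q}\mathbb G_m$, with its tautological cocharacter $\mu_R$ and the associated $h_R$. Let $S$ be the Serre group of $E$, the largest quotient of $R$ satisfying Serre's condition, and let $N$ be the torus $\ker(R\to S)$. The group $S$ is a quotient of an induced torus by an induced torus, so it satisfies the Hasse principle and weak approximation. It is also a quotient of $\Omega$. Put
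$$\Omega_E=\Omega\times_SR .$$

No proper $\Q$-subgroup of $\Omega_E$ contains the image of $(h_\Omega,h_R)$. Indeed, such a subgroup surjects onto both factors. By Goursat's lemma it is their fiber product over a common quotient. That quotient satisfies Serre's condition, so it is a quotient of $S$.

Inertia acts on the Shimura variety of $R$ through a Lubin--Tate character $\rho_R$. By the main theorem of complex multiplication, $(\rho_\Omega,\rho_R)$ is a crystalline germ in $\Omega_E$.

\begin{lem}\label{lem:enlarge}
The torsor $\bx$ and its identifications at $p$ and $\infty$ lift to $\Omega_E$. The trivialization of $\bx^{\infty,p}$ lifts to an isomorphism with the torsor induced from some $N$-torsor $n$ over $\Ap$.
\end{lem}
\begin{proof}
Let $x_R$ be the $R$-torsor with invariant $\mu_R\otimes([\infty]-[p])$. The $S$-torsors induced by $\bx$ and $x_R$ have the same local invariants, so they are isomorphic by the Hasse principle. Choose an isomorphism and form the fiber product. Identify the localizations of $x_R$ with the trivial torsor, $D(\rho_R)$ and $b(h_R)$. The two sets of local identifications over $S$ differ by some $s\in S(\A)$. Changing our choices multiplies $s$ by $S(\Q)$ and by the image of $R(\A)$. By weak approximation we can arrange that $s_p=s_\infty=1$. The lifts of the trivialization away from $p,\infty$ form the torsor $n$.
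\end{proof}

We keep the name $\bx$ for the lift.

\section{Igusa varieties}\label{s:igusa}

Throughout this section $(G,X)$ is of abelian type. We write $\Sh=\Sh(G)$ for the Shimura variety at infinite level, so that $\Sh(L)=G(\Q)\backslash X\times G(\A^\infty)/Z(\Q)^-$.

\subsection{The general setup}\label{ss:setup}

Let $\Sh^\circ$ be the good reduction locus in the diamond of $\Sh$, and let $\pi_{\rm HT}:\Sh^\circ\to\mathrm{Fl}$ be the Hodge--Tate period map. Both are pulled back from the adjoint datum.

\begin{thm}[{\cite[\S1.2]{DHKZ2}, \cite[Thm.~B]{Kim1}}]\label{thm:igs}
There is a v-stack $\mathrm{Igs}$ over $\mathrm{Bun}_G$ with an action of $G(\Ap)$, and a $G(\A^\infty)$-equivariant isomorphism $\Sh^\circ\cong\mathrm{Igs}\times_{\mathrm{Bun}_G}\mathrm{Fl}$ over $\mathrm{Fl}$. The absolute Frobenius of the first factor acts trivially on the fiber product. These data are unique, and functorial in the Shimura datum.
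\end{thm}

Let $\Ig^v_b$ be the v-sheaf of points of $\mathrm{Igs}$ together with an isomorphism from the bundle of $b$ to their image in $\mathrm{Bun}_G$. It has a right action of $\J$, trivial on $Z(\Q)^-$. For a perfect $k$-algebra $A$ define
$$\Ig_b(A)=\Ig^v_b(\Spd A).$$
Let $Y_K$ be the quotient stack of $\Ig_b$ by $K/(K\cap Z(\Q)^-)$. The sheaf $\mathcal L_\xi$ on $Y_K$ is defined by $\xi|_{K_\ell}$.

\begin{prop}\label{prop:rep}
The functor $\Ig_b$ is a perfect scheme, and $Y_K$ has a finite \'etale cover by the perfection of a quasi-projective scheme. The map $\Ig_b(\mathcal O_{C^\flat})\to\Ig^v_b(\Spd C)$ is bijective.
\end{prop}
\begin{proof}
For Hodge type this follows from \cite[\S4 and Thm.~VII]{DHKZ1}. In that case $\Ig_b$ is the perfect Igusa variety, a pro-\'etale torsor over a central leaf, and its v-sheaf has the same canonical compactification as $\Ig_b^v$.

In general we pass through $G_\ad$. Let $K_Z=K_p\cap Z(\Q_p)$, and let $\bar K^p\subset G_\ad(\Ap)$ be a neat level containing the image of $K^p$. Choose a compact open $K'_p\subset G(\Q_p)$ meeting the center in $K_Z$. Its image $\bar K'_p$ is open in $G_\ad(\Q_p)$ and acts freely on $\Sh(G_\ad)/\bar K^p$. Therefore $\Sh(G)/K^pK_Z\to\Sh(G_\ad)/\bar K^p$ is a base change of the finite \'etale map $\Sh(G)/K^pK'_p\to\Sh(G_\ad)/\bar K^p\bar K'_p$. After base change to $\Spd C$, the sheaf $\Ig^v_b$ is a fiber of $\pi_{\rm HT}$. So by v-descent
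\begin{equation}\label{eq:fet}
\Ig^v_b(G)/K^pK_Z\longrightarrow\Ig^v_b(G_\ad)/\bar K^p
\end{equation}
is finite \'etale. Finite \'etale covers of $\Spd A$ and $\mathrm{Spec}\,A$ are the same \cite{Kim2}, so the induced map of functors on perfect rings is finite \'etale too. Dividing by $K_p/K_Z$ gives a finite \'etale map $Y_K(G)\to Y_{\bar K}(G_\ad)$, where $\bar K=\bar K^p\times K_p/K_Z$.

Apply this also to a datum $(G_1,X_1)$ of Hodge type with the same adjoint datum. By weak approximation for $G_\ad$ at $p$ and $\infty$, finitely many prime-to-$p$ translates of the image of $\Sh(G_1)$ cover $\Sh(G_\ad)/\bar K^p$. Hence the objects for $G_\ad$ have finite \'etale covers by finite unions of objects for $G_1$.

All three assertions pass down and up such covers. For representability, note that every finite set of points of an Igusa variety of Hodge type lies in an affine open, so quotients by finite \'etale equivalence relations exist. For the last assertion, note that $\mathcal O_{C^\flat}$ is strictly henselian. We conclude by taking the limit over $K^p$ and $K_Z$ in \eqref{eq:fet}.
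\end{proof}

\subsubsection{Frobenius}\label{sss:frob}
Since $b$ is decent, $\Ig_b$ and its $\J$-action are defined over $\mathbb F_{p^r}$. By Theorem \ref{thm:igs} and v-descent, the canonical trivialization of the absolute Frobenius of $\mathrm{Bun}_G$ lifts to $\mathrm{Igs}$. On the bundle of $b$, its $r$th iterate is given by $b\sigma(b)\cdots\sigma^{r-1}(b)$. Hence the $p^r$-Frobenius endomorphism of $\Ig_b$ is the right translation by $(r\nu_b)(p)$. The sign does not depend on $G$ and can be read off in the Siegel case. There Frobenius composes a trivialization $\mathbb X\to A[p^\infty]$ with the inverse of the Frobenius isogeny of $\mathbb X$, and that isogeny is $(r\nu_b)(p)^{-1}$.

\subsubsection{Classical points}
For a crystalline germ $\rho$ of type $\mu$, let $\Sh_\rho$ be the set of $y\in\Sh(L)$ such that $\sigma(y)=y\rho(\sigma)$ for all $\sigma$ near $1$.

\begin{lem}\label{lem:classical}
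There is a $G(\Ap)$-equivariant bijection $\Ig_{D(\rho)}(k)\cong\Sh_\rho$, functorial in $(G,X,\rho)$.
\end{lem}
\begin{proof}
The crystalline comparison presents the bundle of $D(\rho)$ as the modification of the trivial bundle at a point $t_\rho\in\mathrm{Fl}(C)$. It is Galois equivariant if the trivial bundle carries the action $\rho$. So Theorem \ref{thm:igs} and Proposition \ref{prop:rep} identify $\Ig_{D(\rho)}(\mathcal O_{C^\flat})$ with $\pi_{\rm HT}^{-1}(t_\rho)(C)$, where $\sigma$ acts on the latter by $y\mapsto\sigma(y)\rho(\sigma)^{-1}$. Take the points fixed by an open subgroup. On the first side we get the $k$-points, as the invariants in $\mathcal O_{C^\flat}$ are $k$. On the second side we get $\Sh_\rho$, since each point of $\Sh_\rho$ lies in $\Sh^\circ$ and has period $t_\rho$.
\end{proof}

An isomorphism of isocrystals $\alpha:D(\rho)\to D(\rho')$ therefore induces a bijection $\alpha_*:\Sh_\rho\to\Sh_{\rho'}$, compatible with composition and with morphisms of Shimura data. For $g\in G(\Q_p)$, the map $D(g)_*$ is the translation by $g^{-1}$. In the Siegel case, the moduli description \cite{Zha,DHKZ1} shows that the reductions of $y$ and $\alpha_*y$ are related by a quasi-isogeny which respects the prime-to-$p$ level structures and induces $\alpha$.

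\subsection{The points of Igusa varieties}

\subsubsection{Auxiliary data}\label{sss:aux}
By \cite[2.3.10]{Del} and \cite[Lem.~3.4.13]{Kis}, there is a datum $(G_1,X_1)$ of Hodge type with an isogeny $G_{1,\der}\to G_\der$ identifying connected components $X_1^+=X^+$, such that $\pi_1(G_{1,\der})$ is a sum of modules induced from $\Z/2\Z$. For $h\in X^+$ let $h_1\in X_1^+$ be the corresponding point and $A_h$ its abelian variety.

Fix a special point of $X^+$. Take $E$ as in \S\ref{sss:enlarge}, containing the fields of definition of the cocharacters of this point in $G$ and $G_1$. Put
$$G_2=G_1\times_{G_1^\ab}R,\qquad h_2=(h_1,h_R).$$
The group $G_3=(G_1\times_{G_\ad}G)^\circ$ equals $G_1\times_{G_1^\ab}G_3^\ab$. So the map $R\to G_3^\ab$ defined by $\mu$ gives a morphism of Shimura data $G_2\to G$.

The special point defines a section $R\to G_2$. Its first component kills $N$, by Serre's condition. Thus
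\begin{equation}\label{eq:pi1}
\pi_1(G_2)=X_*(R)\oplus\pi_1(G_{1,\der}),\qquad X_*(N)\subset X_*(R).
\end{equation}
This has two consequences, which hold equally for all inner twists of $G_2$. By Hilbert 90, $n$ induces the trivial $G_2$-torsor. By Shapiro's lemma and Chebotarev's theorem, $\ker^1(\Q,Z(\widehat G_2))$ is trivial, and hence so is $\ker^1(\Q,G_2)$.

For a totally real field $F$, put $G^F=\Res_{F/\Q}G_F$, with the Shimura datum $X^F$ containing the diagonal image of $X$. The same $E$ serves for $G^F$. To see this, replace $G_1$ by the subgroup of $G_1^F$ with rational multiplier, and use the diagonal special point.

Let $X^\circ$ be the set of $h\in X$ for which the Hodge structure on $\mathrm{Lie}\,G_\ad$ belongs to $\mathbf A$. It contains all special points.

\begin{lem}\label{lem:good}
\begin{enumerate}
\item Each $h\in X^\circ$ is induced by a unique homomorphism $\varphi_h:\Omega_E\to G$. Its restriction to $N$ is central and independent of $h$. Write $x(h)$ and $\rho_h$ for the images of $\bx$ and $(\rho_\Omega,\rho_R)$.
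\item $\Sh_\rho$ consists of the points $[h,g]$ with $h\in X^\circ$ and $g_p^{-1}\rho_hg_p=\rho$.
\item The class of $x(h)$ lies in $\cI_{D(\rho_h)}$.
\end{enumerate}
\end{lem}
\begin{proof}
By real approximation we may assume that $h\in X^+$. The monodromy operator of $A_h$ is a nilpotent element of $\mathrm{Lie}\,G_1$. So $A_h$ has good reduction exactly when an open subgroup of inertia acts trivially on the $\ell$-adic realization of $\mathrm{Lie}\,G_\ad$. This condition is equivalent to $h\in X^\circ$, and it holds if $[h,g]\in\Sh_\rho$.

For such $h$, the variety $A_h$ defines $\Omega\to G_1$, and hence $\Omega_E\to G_2\to G$. Uniqueness follows from \S\ref{sss:enlarge}. This proves (1).

Since $\Sh(G_2)$ embeds in $\Sh(G_1)\times\Sh(R)$, inertia acts on $[h_2,1]$ through $\rho_{h_2}$. It therefore acts on $[h,g]$ through $g_p^{-1}\rho_hg_p$. Any other germ of type $\mu$ describing this action differs by a central crystalline character of weight zero, whose germ is trivial. This proves (2).

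The torsor $x(h_2)$ is trivial away from $p,\infty$, and has invariants $-\mu$ at $p$ and $\mu$ at $\infty$. As $\ker^1(\Q,G_2)$ is trivial, its global invariant is $\mu\otimes([\infty]-[p])$. Pushing forward to $G$ proves (3).
\end{proof}

\subsubsection{The reduction map}
Let $n_G$ be the $G$-torsor induced from $n$. Since $N$ is central, its automorphism group is $G(\Ap)$. Let $\mathcal Y(b)$ be the set of isomorphism classes of triples
$$x\in\cI_b,\qquad\eta^p:n_G\xrightarrow{\sim}x^{\infty,p},\qquad\eta_p:b\xrightarrow{\sim}x_p,$$
modulo $Z(\Q)^-$. The group $\J$ acts on the right, and an isomorphism $\alpha:b\to b'$ acts by $\eta_p\mapsto\eta_p\alpha^{-1}$. Lemma \ref{lem:good} gives a $G(\Ap)$-equivariant map
$$\red:\Sh_\rho\to\mathcal Y(D(\rho)),\qquad[h,g]\mapsto(x(h),\,g^p,\,D(g_p)).$$

\begin{thm}\label{thm:points}
The map $\red$ is bijective and commutes with all $\alpha_*$. Hence there is a $\J$-equivariant bijection $\Ig_b(k)\cong\mathcal Y(b)$.
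\end{thm}
\begin{proof}
\emph{(a) Compatibility with $\alpha_*$.} This is clear for $\alpha=D(g)$, and thus for tori. For $G_1$, functoriality with respect to a Siegel embedding gives a quasi-isogeny between the reductions of $y$ and $\alpha_*y$, compatible with the level structures and with $\alpha$. It preserves the tensors defining $G_1$, because this can be tested $\ell$-adically. By Proposition \ref{prop:red} it is the required isomorphism $f_1$ of $G_1$-torsors.

For $G_2$, project to $G_1$ and $R$. We obtain $f_1$ as above, while the two level structures on $x_R$ differ by some $t\in R(\Q)^-$. The image of $t$ in $G_1^\ab(\A^\infty)$ is the rational point induced by $f_1$. Since $G_1^\ab(\Q)$ is discrete, we can write $t=t_0z$, where $t_0\in R(\Q)$ and $z$ is a limit of rational points of the central subgroup $\ker(G_2\to G_1)$. Then $(f_1,t_0)$ is the required isomorphism.

For $G$, a Hecke translation reduces us to $y=[h,1]$ with $h\in X^+$. Pull back the Hodge filtration of $D(\rho')$ along $\alpha$ and lift it to $D(\rho_{h_2})$. The lift is weakly admissible, so it is the pullback of a Hodge filtration along some $\alpha_2:D(\rho_{h_2})\to D(\rho_2')$. By \S\ref{ss:crys}, $\alpha$ is the image of $\alpha_2$ followed by some $D(g)$. Both cases have been treated.

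\smallskip
\emph{(b) Every filtered isomorphism $f:x(h)\to x(h')$ is induced by a unique $\gamma\in G(\Q)$ with $\gamma h=h'$.} We may assume that $h,h'\in X^+$. Lift the adjoint image of $f$ to $f_1\in G_1(\Qb)$. It matches the Newton homomorphisms of $x(h_1)$ and $x(h_1')$, since it does so in $G_\ad$ and $G_1^\ab$. Thus $f_1$ is a $\Qb$-point of their scheme of isomorphisms, and so an element of $\Hom(A_{h,k},A_{h',k})\otimes\Qb$. It preserves the Hodge filtrations, and so do its coordinates in a $\Q$-basis of $\Qb$. These coordinates lift to characteristic zero \cite[Thm.~3.15]{BO}.

We obtain $\gamma_1\in\Hom(A_h,A_{h'})\otimes\Qb$. As $\bx$ is faithful, $\gamma_1$ lies in $G_1(\Qb)$. Any $\gamma\in G(\Qb)$ with the same adjoint image conjugates $\varphi_h$ to $\varphi_{h'}$, because it does so in $G_\ad$ and $G^\ab$ and $\Omega_E$ is connected. The transporter of $\varphi_h$ to $\varphi_{h'}$ maps to the scheme of isomorphisms $x(h)\to x(h')$ injectively, $Z$-equivariantly and over $\Q$. After multiplication by an element of $Z(\Qb)$, our $\gamma$ maps to $f$. It is then rational.

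An isomorphism between the triples $\red(y)$ and $\red(y')$ is filtered. So (b) shows that $\red$ is injective.

\smallskip
\emph{(c) Special lifts over a totally real field.} Let $x\in\cI_b$, and let $T$ be a maximal torus of $I_x$. Geometrically it is a maximal torus of $G$, the homomorphism $\nu_x$ factors through it, and $(T/Z)(\R)$ is compact. Let $\nu_p\in X_*(T)_\Q$ be the component of $\nu_x$ at $p$, and let $W\mu\subset X_*(T)$ be the set of conjugates of $\mu$.

Since $b\in B(G_{\Q_p},\mu^{-1})$, the point $-\nu_p$ lies in the average over $\sigma\in\Gamma_p$ of the convex hulls of the sets $\sigma(W\mu)$. Clearing denominators, we find a finite Galois extension $F_p/\Q_p$ splitting $T$, and $\mu_\sigma\in W\mu$, such that
$$-\nu_p=\frac1{[F_p:\Q_p]}\sum_{\sigma\in\mathrm{Gal}(F_p/\Q_p)}\sigma\mu_\sigma .$$
Choose a totally real $F$ with $F\otimes\Q_p=F_p$. Placing $\mu_\sigma$ at the embedding $\sigma^{-1}$ gives a cocharacter $\mu^F$ of $T^F$. It is conjugate in $G^F$ to the diagonal $\mu$, and its $\Gamma_p$-average is $-\nu_p$. These properties persist when we replace $F$ by its Galois closure, as we now do. Let $h_0:\mathbb S\to T^F_\R$ correspond to $\mu^F$, and let $x^F$ be the $G^F$-torsor induced by $x$.

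Suppose that $t$ is a $T^F$-torsor such that $\nu_t=\nu_{x^F}$, $t_\infty\cong b(h_0)$, and $\kappa(t)$ maps to $\kappa_{X^F}$. Then $t^{-1}x^F$ is an ordinary torsor with trivial $\kappa$. It is trivial over $\R$ by Lemma \ref{lem:real}, and hence trivial by (K2). A trivialization embeds $T^F$ in $G^F$ so that $t$ induces $x^F$. By the same lemma, $h_0\in X^F$.

We use this twice. First take $t$ with invariant $\mu^F\otimes([\infty]-[p])$. Its Newton homomorphism is correct at $p$ by construction. It is correct at $\infty$ because $\mu^F+\overline{\mu^F}$ is central and has the right image in the abelianization. So $h_0$ is a special point, and $\varphi_{h_0}:\Omega_E\to T^F$ exists. Next take $t=\varphi_{h_0}(\bx)$, which is allowed by Lemmas \ref{lem:enlarge} and \ref{lem:good}(3). For the new embedding we have $x(h_0)\cong x^F$.

\smallskip
\emph{(d) Descent.} Choose an isomorphism $x_p\cong D(\rho)$. It gives a filtration on $x_p$, and hence on $x^F_p$. By (c), and by (a) for $G^F$, there is $h_F\in(X^F)^\circ$ with a filtered isomorphism $x(h_F)\cong x^F$. We may take $h_F$ in the distinguished connected component.

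The group $\mathrm{Gal}(F/\Q)$ acts on $G^F$ with fixed subgroup $G$. The reduction $x$ of $x^F$ to $G$ is given by filtered descent isomorphisms $\tau_*x^F\cong x^F$. By (b) for $G^F$, they come from a cocycle $g_\tau\in G(F)$ with $g_\tau\tau(h_F)=h_F$. Let $B$ be the ordinary $G$-torsor of this cocycle, and put $G'=\Aut(B)\subset G^F$. Then $\varphi_{h_F}$ factors through $\varphi':\Omega_E\to G'$, and
$$x\cong\varphi'(\bx)\,B .$$

Let $G_2'\subset G_2^F$ be the inner twist of $G_2$ by the same cocycle. The proof of Lemma \ref{lem:good} lifts $\varphi_{h_F}$ to $G_2^F$. The lift is invariant under the twisted action of $\mathrm{Gal}(F/\Q)$, since its adjoint and abelian parts are. So it lands in $G_2'$. By the consequences of \eqref{eq:pi1}, the argument for Lemma \ref{lem:good}(3) gives $\kappa(\varphi'(\bx))=\kappa_X$. Hence $\kappa(B)=0$.

By Lemma \ref{lem:real} and (K2), $B$ is trivial, and a trivialization carries $h_F$ to some $h\in X$. The adjoint Hodge structure of $h$ is contained in that of $h_F$, so $h\in X^\circ$ and $x(h)\cong x$. Finally, $G(\Ap)$ and the isomorphisms $\alpha$ permute the level structures on $x$ transitively. So $\red$ is surjective by (a).

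The last assertion follows from Lemma \ref{lem:classical}, on choosing $\rho$ with $D(\rho)\cong b$.
\end{proof}

\subsection{The trace formula for Igusa varieties}

The torsor $n_G$ is trivial. A trivialization gives an element $g_E\in G_\ad(\Ap)$ whose coboundary in $Z$ is, up to sign, the image of $n$. Theorem \ref{thm:points} then reads
\begin{equation}\label{eq:LR}
\Ig_b(k)\cong\coprod_{x\in\cI_b}Z(\Q)^-\,g_EI_x(\Q)g_E^{-1}\backslash\J .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Suppose that $\delta\in I_x(\Q)$ lies in a conjugate of $Z(\Q)^-K$. Since $(I_x/Z)(\R)$ is compact, the image of $\delta$ in $I_x/Z$ has finite order, and it is trivial as $K$ is small. By \eqref{eq:LR}, the $k$-points of $Y_K$ have no automorphisms. So by Proposition \ref{prop:rep}, $Y_K$ is the perfection of a quasi-projective scheme.

By linearity let $\phi=\vol(K)^{-1}\mathbf 1_{KgK}$. It acts through the correspondence $Y_K\leftarrow Y_{K\cap gKg^{-1}}\to Y_K$ given by translation and projection. Choose models over $\mathbb F_{p^r}$ for which the projection is finite \'etale. After composition with a power of Frobenius, the translation descends to a finite map of the models. By \S\ref{sss:frob}, passing to $\phi^{(j)}$ twists the correspondence by the $p^j$-Frobenius. For large $j$, the theorem of Fujiwara and Varshavsky \cite[Thm.~2.3.2]{Var} says that the trace is the sum, over the fixed points, of the traces on the stalks.

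Put $g_j=g\,(j\nu_b)(p)$. In the component of \eqref{eq:LR} indexed by $x$, the fixed points above the class of $z\in\J$ correspond to the $\delta\in I_x(\Q)/\fX_\Q$ with $z^{-1}g_E\delta g_E^{-1}z\in Kg_jK$. The trace on the stalk is $\tr\xi(\delta)$. By the first paragraph each $K$-orbit has volume $\vol(K)$. Therefore
\begin{equation}\label{eq:twisted}
\tr(\phi^{(j)}|[H_c]_{b,\xi})=T(\phi^{(j)}\circ\mathrm{Ad}\,g_E).
\end{equation}
The bound on $j$ does not depend on $E$. We fix $j$ and choose $E$ so as to remove $g_E$.

By \eqref{eq:unfold} below, $T$ is a combination of orbital integrals on the $z$-extension. For $\phi^{(j)}$ and all its $G_\ad(\Ap)$-conjugates, the terms that can be nonzero lie over one finite set of $\R$-elliptic stable classes $\gamma$, taken modulo the center. For each such $\gamma$ choose a maximal torus $T_\gamma\subset G^*$ which contains the image of $\gamma$ and is elliptic over $\R$. Take $E$ large enough to split all the $T_\gamma$.

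A conjugate of $\mu$ in $X_*(T_\gamma)$ defines a map $R\to T_\gamma$. Its composite with $T_\gamma\to T_\gamma/Z$ kills $N$, because $(T_\gamma/Z)(\R)$ is compact. So its restriction to $N$ is central, and it equals our map $N\to Z$, as one sees in $G^\ab$. By Hilbert 90, $n$ becomes trivial in $T_\gamma$.

Let $\delta\in G(\Q_v)$ lie over $\gamma$, with $v\ne p,\infty$. Then $\pi_1(G_\delta^\circ)$ is a quotient of $X_*(T_\gamma)$, so $n_v$ becomes trivial in $G^\circ_\delta$ by (K2). Thus $g_{E,v}$ is the product of an element coming from $G(\Q_v)$ and an element of $(G_\delta^\circ/Z)(\Q_v)$. Conjugation by $g_E$ therefore changes none of the orbital integrals, and \eqref{eq:twisted} gives the theorem.
\end{proof}

\section{Stabilization}\label{s:stabilization}\label{s:stab}

Now $(G,X)$ is an arbitrary Shimura datum and $\phi$ is acceptable. By linearity we assume that $\phi=\prod_v\phi_v$.

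\subsection{Initial steps}\label{ss:initial}

\subsubsection{Passage to a $z$-extension}
Let $Z_1=\ker(\tilde G\to G)$. Lift the Shimura datum to $(\tilde G,\tilde X)$, and let $\tilde b$ be the unique lift of $b$ in $B(\tilde G_{\Q_p},\tilde\mu^{-1})$. As $Z_1$ is induced, $A(Z_1)$ is torsion free, so $0\to A(Z_1)\to A(\tilde G)\to A(G)\to0$ is exact. The same holds locally. By (K1) and (K3), a $G$-torsor then has a unique lift with any prescribed lift of its invariant. Hence $\cI_{\tilde b}\to\cI_b$ is bijective.

The maps $I_{\tilde x}(\Q)\to I_x(\Q)$ and $\tilde\J\to\J$ are surjective. So \eqref{eq:T} is unchanged if we pull back $\phi$, $\xi$ and $\fX$ to $\tilde G$. The elliptic endoscopic data of $G$ and $\tilde G$ correspond, with the same constants $\iota(\fe)$; see \cite[\S\S7.2, 8.2]{KSZ}. We therefore drop the tildes and assume that $G_\der$ is simply connected.

\subsubsection{Unfolding}
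Let $c_v$ be the $\zeta$-cocycle $u$ for $v\neq p,\infty$, and put $c_p=bu$ and $c_\infty=b(h)u$. Let $J_v$ be its automorphism group, and put $J(\A)=\J\times J_\infty(\R)$. Define $\phi_\infty=\tr\xi/\vol(J_\infty(\R)/Z(\R))$.

A semisimple $\delta\in J_v(\Q_v)$ can be written as $g\gamma g^{-1}$ with $\gamma\in G^*(\Q_v)$ and $g\in G^*(\Qb_v)$ \cite[\S4]{Kot82}. We say that $\delta$ lies over $\gamma$. Then
$$c_\delta(w)=g^{-1}c_v(w)\,w(g)$$
is a $\zeta$-cocycle in the connected group $I=G^*_\gamma$. The map $\delta\mapsto c_\delta$ identifies the conjugacy classes over $\gamma$ with the fiber of $B_\zeta(\Q_v,I)\to B_\zeta(\Q_v,G^*)$ above $c_v$. In the same way, $B_\zeta(\Q,I)$ classifies the pairs $(x,\delta)$ lying over $\gamma\in G^*(\Q)$, where $x$ is a $G$-torsor and $\delta\in I_x(\Q)$.

Suppose that $(x,\delta)$ contributes to \eqref{eq:T}. As $\delta\in J_\infty(\R)$, it is semisimple and lies over an $\R$-elliptic $\gamma\in G^*(\Q)$. Since $\delta_p$ is acceptable, its centralizer in $G$ centralizes $\nu_b$. So all the $c_{\delta_v}$ are basic. It follows that the centralizer of $\delta$ in $I_x$ is an inner form of $I$, with localizations $J_{v,\delta_v}$.

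Write $\tau_\fX(I)=\vol(I(\Q)\backslash I(\A)/\fX)$ for the Tamagawa measure. This number is invariant under inner twisting \cite{Kot88}. Unfolding \eqref{eq:T} gives
\begin{equation}\label{eq:unfold}
T(\phi)=\sum_\gamma\frac{\tau_\fX(I)}{|\Stab(\gamma)|}\sum_\delta m(\delta)\,O_\delta(\phi\phi_\infty).
\end{equation}
Here $\gamma$ runs over the $\R$-elliptic stable classes in $G^*(\Q)$ modulo $\fX_\Q$, and $\Stab(\gamma)\subset\fX_\Q$ is the stabilizer. The inner sum is over the conjugacy classes in $J(\A)$ which lie over $\gamma$ and are acceptable at $p$. Finally $m(\delta)$ counts the classes $c\in B_\zeta(\Q,I)$ with localizations $c_{\delta_v}$ and with $d_G(c,u)=\kappa_X$.

Only finitely many $\gamma$ lie under the support of $\phi\phi_\infty$, because rational points are discrete in the adelic points of the affine variety of semisimple classes. Each inner sum is finite by \cite[Prop.~7.1]{Kot86}.

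\subsubsection{The obstruction}
Put $\Lambda=\ker(\pi_1I\to\pi_1G)$ and $E_v=\ker(A_v(I)\to A_v(G))$. Let $\mathfrak E$ be the cokernel of
$$\ker(A(I)\to A(G))\longrightarrow\textstyle\bigoplus_vE_v .$$
By right exactness and \eqref{eq:A}, $\mathfrak E$ is a quotient of $\Lambda_\Gamma$. Its characters are the elements of $(Z(\widehat I)/Z(\widehat G))^\Gamma$ which lift to $Z(\widehat I)^{\Gamma_v}$ for every $v$. These form Kottwitz's finite group $\fK(I/\Q)$ \cite[\S4.6]{Kot86}.

By Lemma \ref{lem:exist}(1), a maximal torus of $I$ carries a global $\zeta$-cocycle $c^1$. Since its cocharacter group surjects onto $\pi_1G$, we can arrange that $d_G(c^1,u)=\kappa_X$. Then $d_I(c_{\delta_v},c^1)$ lies in $E_v$. It vanishes for almost all $v$, by Lemma \ref{lem:exist}(3) and \cite[Prop.~7.1]{Kot86}. Let $\obs(\delta)\in\mathfrak E$ be the class of this family. By \eqref{eq:d} it does not depend on $c^1$. Let $e(\delta)=\prod_ve(J_{v,\delta_v})$ be the product of the Kottwitz signs.

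\begin{prop}\label{prop:prestab}
With $\gamma$ and $\delta$ as in \eqref{eq:unfold},
$$T(\phi)=\tau_\fX(G)\sum_\gamma\frac1{|\Stab(\gamma)|}\sum_{\varkappa\in\fK(I/\Q)}\sum_\delta\langle\obs(\delta),\varkappa\rangle^{-1}e(\delta)\,O_\delta(\phi\phi_\infty).$$
\end{prop}
\begin{proof}
Twist $I$ by a basic global $\zeta$-cocycle, which exists by Lemma \ref{lem:exist}(2), and apply (K2) to the twist. By \eqref{eq:d}, the map $c\mapsto d_I(c,c^1)$ identifies the classes counted by $m(\delta)$ with the elements of $\ker(A(I)\to A(G))$ having localizations $d_I(c_{\delta_v},c^1)$. So $m(\delta)=0$ unless $\obs(\delta)=0$. In that case $m(\delta)$ equals
$$m_0=|\ker(\ker^1(\Q,I)\to\ker^1(\Q,G))|,$$
and $e(\delta)=1$ because the local centralizers come from a global group. Now $m_0\tau(I)=\tau(G)|\fK(I/\Q)|$ by \cite[\S9]{Kot86} and \cite{Kot88}. Also $\tau_\fX(I)/\tau(I)=\tau_\fX(G)/\tau(G)$, as $\gamma$ is elliptic. Fourier inversion on $\mathfrak E$ finishes the proof.
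\end{proof}

\subsection{Stabilization away from $p$}\label{ss:away}

Fix an elliptic endoscopic datum $\fe=(H,{}^LH,s,\eta)$. For each $v$ choose $s_v\in Z(\widehat H)^{\Gamma_v}\cap sZ(\widehat G)$.

\subsubsection{Transfer factors}
Let $\Delta^*_v$ be the transfer factors for $(H,G^*)$ attached to a global pinning, extended to $(G,H)$-regular elements \cite{LS87,LS90}. We recall three properties; see \cite[\S\S2.4--2.6]{BMS}. Their product is $1$ on matching rational elements. The fundamental lemma holds for them at almost all places. For a stable conjugate $\gamma'=g\gamma g^{-1}$, with cocycle $a_\sigma=g^{-1}\sigma(g)$,
\begin{equation}\label{eq:equiv}
\Delta^*_v(\gamma_H,\gamma')=\Delta^*_v(\gamma_H,\gamma)\langle\kappa(a),s_v\rangle^{-1}.
\end{equation}
(The opposite sign convention amounts to replacing $s$ by $s^{-1}$.)

As we did for $I$, choose a global $\zeta$-cocycle $c^H$ in a maximal torus of $H$ with $d_G(c^H,u)=\kappa_X$. Let $\gamma_H\in H(\Q_v)$ be $(G,H)$-regular, with image $\gamma\in G^*(\Q_v)$. Its centralizer is an inner form of $I$, which gives a map $\pi_1(I/Z_0)\to\pi_1(H/Z_0)$. For $\delta\in J_v(\Q_v)$ over $\gamma$, define
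\begin{equation}\label{eq:Delta}
\Delta_v(\gamma_H,\delta)=\Delta_v^*(\gamma_H,\gamma)\,\langle d_H(c_\delta,c^H),s_v\rangle^{-1}.
\end{equation}
Replacing $\gamma$ by $\gamma'$ subtracts $\kappa(a)$ from $d_H(c_\delta,c^H)$, by (K1). So by \eqref{eq:equiv} the definition is independent of $\gamma$.

Central translation does not change $c_\delta$, so $\Delta_v$ transforms under the center as $\Delta_v^*$ does. All functions on $H$ below accordingly transform under $\fX$ by the character specified in \cite[\S4.1.3]{BMS}.

\begin{lem}\label{lem:product}
Let $\gamma_H\in H(\Q)$ be $(G,H)$-regular with $\R$-elliptic image $\gamma\in G^*(\Q)$, and let $\varkappa\in\fK(I/\Q)$ be the image of $s$. For $\delta\in J(\A)$ over $\gamma$,
$$\textstyle\prod_v\Delta_v(\gamma_H,\delta_v)=\langle\obs(\delta),\varkappa\rangle^{-1}.$$
\end{lem}
\begin{proof}
Write $d_H(c_{\delta_v},c^H)=d_H(c_{\delta_v},c^1)+d_H(c^1,c^H)$. The first terms give the right side. The second terms are the localizations of an element of $\ker(A(H)\to A(G))$. This element comes from $A(\Lambda_H)$, where $\Lambda_H=\ker(\pi_1H\to\pi_1G)$. All the $s_v$ restrict to the same invariant character of $\Lambda_H$, so the second terms contribute $1$ by \eqref{eq:A}.
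\end{proof}

\begin{lem}\label{lem:factor}
Let $M\subset G^*_{\Q_v}$ and $H_M\subset H_{\Q_v}$ be Levi subgroups such that $\fe$ restricts to an endoscopic datum $(H_M,s_v)$ for $M$, with transfer factor $\Delta^M$. Let $c$ be a basic $\zeta$-cocycle in $M$, with automorphism group $J$. Then
$$(\gamma_H,\delta)\longmapsto\Delta^M(\gamma_H,\gamma)\langle d_H(c_\delta,c^H),s_v\rangle^{-1}$$
is a Langlands--Shelstad transfer factor for $(H_M,J)$ on all $(M,H_M)$-regular elements.
\end{lem}
\begin{proof}
Write $c_w=z_wm_w$, where $z_w$ is central in $M$ and $m$ is a cochain of $\Gamma_v$ in $M_{\rm sc}$. Consider two strongly regular matching pairs, lying over $\gamma$ and $\gamma'$ in maximal tori $T$ and $T'$ of $M$. Define $m_\delta$ and $m_{\delta'}$ in the same way as $c_\delta$ and $c_{\delta'}$, using conjugating elements in $M_{\rm sc}$.

The relative transfer factors for $J$ and for $M$ differ only in the term $\Delta_{\mathrm{III}_1}$ of \cite[(3.4)]{LS87}. This term pairs the cocycle $(m_\delta,m_{\delta'})$ in $(T_{\rm sc}\times T'_{\rm sc})/Z(M_{\rm sc})$ with the character $(\lambda,\lambda')\mapsto s_v(\lambda'-\lambda)$ of the cocharacter group. Here the center is embedded diagonally. Now $(m_\delta,m_{\delta'})$ and $(c_\delta,c_{\delta'})$ have the same image in the torus $(T\times T')/Z(M)$. Subtraction into $\pi_1H$ factors through the cocharacter group of this torus. So the term equals $\langle d_H(c_\delta,c_{\delta'}),s_v\rangle^{-1}$, and \eqref{eq:d} proves the lemma for strongly regular elements.

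For a general pair, the transfer factor is a limit along matching maximal tori through $\gamma_H$ and $\delta$ \cite[\S2.4]{LS90}. Transfer these tori to $M$ and use one conjugating element $g$ throughout. Then $c_\delta$ is constant along the torus, so our formula passes to the limit.
\end{proof}

For each place $v$ we shall construct a function $f_v$ on $H(\Q_v)$ such that
\begin{equation}\label{eq:match}
SO_{\gamma_H}(f_v)=\sum_\delta\Delta_v(\gamma_H,\delta)\,e(J_{v,\delta})\,O_\delta(\phi_v)
\end{equation}
for all $(G,H)$-regular $\gamma_H$. The sum is over the conjugacy classes lying over the image of $\gamma_H$, and measures on centralizers are compatible under inner twisting.

\subsubsection{Stabilization away from $p$ and $\infty$}
By Lemma \ref{lem:factor} with $M=G^*$, the function $\Delta_v$ is a transfer factor for $(H,G)$. Let $f_v$ be a transfer of $\phi_v$; it exists by the work of Waldspurger and Ng\^o, see \cite[\S2.6]{BMS}. Then \eqref{eq:match} holds by \cite[Lem.~2.4.A]{LS90}. For almost all $v$, Lemma \ref{lem:exist}(3) applied to $u$ and $c^H$ identifies $G$ with $G^*$ over $\Z_v$ in such a way that $\Delta_v=\Delta_v^*$. So we may take $f_v$ to be the unit element for almost all $v$.

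\subsubsection{Stabilization at $\infty$}
If no elliptic maximal torus $T_\infty$ of $G_\R$ comes from $H_\R$, put $f_\infty=0$. Otherwise choose $h\in X$ factoring through $T_\infty$. Then $T_\infty$ is also a maximal torus of $J_\infty$. For $\gamma_0\in T_\infty(\R)$ write $\delta$ for the same element in $J_\infty(\R)$. Its class is the only one over the corresponding $\gamma$, because $J_\infty$ is anisotropic modulo its center.

Let $\Delta'$ be the transfer factor for $(H,G_\R)$ given by Lemma \ref{lem:factor} with $c=u$. By \eqref{eq:d},
$$\Delta_\infty(\gamma_H,\delta)=\Delta'(\gamma_H,\gamma_0)\langle\mu_h,s_\infty\rangle^{-1}.$$
Also $O_\delta(\phi_\infty)=\tr\xi(\gamma_0)/\vol(J_{\infty,\delta}(\R)/Z(\R))$. Thus \eqref{eq:match} is exactly the identity satisfied by Kottwitz's function for the factor $\Delta'$ \cite[\S7]{Kot90}, \cite[Lem.~4.2.4]{BMS}. We take this function as $f_\infty$. By the latter lemma, $SO_{\gamma_H}(f_\infty)=0$ for every semisimple $\gamma_H$ which is not both elliptic and $(G,H)$-regular.

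\subsection{Stabilization at $p$}\label{ss:atp}

The conjugacy class of the Newton homomorphism $\nu$ of $c_p$ is Galois stable. Since $G^*$ is quasi-split, we may replace $c_p$ by an equivalent $\zeta$-cocycle for which $\nu$ is defined over $\Q_p$. Then $c_p$ is a basic $\zeta$-cocycle in the centralizer $M$ of $\nu$ in $G^*_{\Q_p}$, and $J_p=J_b$ is the corresponding inner twist. The group $M$ need not transfer to $G_{\Q_p}$.

Let $\mathcal N$ be a set of representatives for the $H(\Q_p)$-conjugacy classes of rational homomorphisms $\nu_H:\D_{\Q_p}\to H$ whose geometric class maps to that of $\nu$. This set is finite. Let $H_\nu$ be the centralizer of $\nu_H\in\mathcal N$. Conjugate $\eta$ so that $\nu_H$ and $\nu$ become the same rational character of the dual torus. Then $\eta({}^LH_\nu)\subset{}^LM$, so $(H_\nu,s_p)$ is an endoscopic datum for $M$. By \cite[Lem.~4.3.6]{BMS}, which concerns only quasi-split groups, there is a transfer factor $\Delta^M$ for it with
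\begin{equation}\label{eq:levi}
\Delta_p^*(\gamma_H,\gamma)=|D^{G^*}_M(\gamma)|^{1/2}\,|D^H_{H_\nu}(\gamma_H)|^{-1/2}\,\Delta^M(\gamma_H,\gamma).
\end{equation}
Here $D$ denotes the relative Weyl discriminant.

Transfer $\phi_p\,|D^{G^*}_M|^{1/2}$ from $J_p$ to a function $\phi^{\nu_H}$ on $H_\nu(\Q_p)$, using the factor of Lemma \ref{lem:factor}. Having acceptable image in $M$ is an open, closed and stably invariant condition. We may therefore assume that it holds on the support of $\phi^{\nu_H}$.

By \cite[Lem.~2.7.7]{BMS} and \cite[\S3]{KS}, the function $\phi^{\nu_H}$ has an \emph{ascent} $f^{\nu_H}$ on $H(\Q_p)$. Its stable orbital integrals vanish on the semisimple stable classes which contain no $\nu_H$-acceptable element of $H_\nu(\Q_p)$. At such an element,
\begin{equation}\label{eq:ascent}
SO^H_{\gamma_H}(f^{\nu_H})=|D^H_{H_\nu}(\gamma_H)|^{-1/2}\,SO^{H_\nu}_{\gamma_H}(\phi^{\nu_H}).
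\end{equation}
Define $f_p=\sum_{\nu_H\in\mathcal N}f^{\nu_H}$.

\begin{prop}
The function $f_p$ satisfies \eqref{eq:match}.
\end{prop}
\begin{proof}
Let $\gamma\in G^*(\Q_p)$ be an image of $\gamma_H$. There is at most one conjugate $\nu'$ of $\nu$ which commutes with $\gamma$ and makes it acceptable. Indeed, such a $\nu'$ is central in $I$, so it factors through any maximal torus containing $\gamma$. Choose a system of positive roots containing all $\alpha$ with $|\alpha(\gamma)|<1$. Then $\nu'$ is dominant, which determines it.

If no $\nu'$ exists, both sides of \eqref{eq:match} vanish by the conditions on supports. Otherwise $\nu'$ is rational, by uniqueness. It corresponds to a central homomorphism $\nu_H$ into the centralizer of $\gamma_H$. After conjugation in $H(\Q_p)$ we may assume that $\nu_H\in\mathcal N$. Rational homomorphisms from $\D_{\Q_p}$ which are geometrically conjugate are rationally conjugate. So by uniqueness again, no other element of $\mathcal N$ contributes to $SO_{\gamma_H}(f_p)$.

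An element $\delta$ over $\gamma$ is acceptable exactly when $(\delta,\nu)$ is conjugate to $(\gamma,\nu')$. This says that $\delta$ matches $\gamma_H$ for the pair $(H_\nu,J_p)$. Now choose $\gamma$ in $M(\Q_p)$ with $\nu'=\nu$; then $I=M_\gamma$. The transfer identity for $\phi^{\nu_H}$, together with \eqref{eq:ascent}, \eqref{eq:levi} and \eqref{eq:Delta}, gives \eqref{eq:match}.
\end{proof}

\subsection{Final steps}\label{ss:final}

Put $f^\fe=\prod_vf_v$. As in \cite[\S4.4]{BMS},
$$\ST^H(f^\fe)=\tau_\fX(H)\sum_{\gamma_H}|\Stab(\gamma_H)|^{-1}SO_{\gamma_H}(f^\fe),$$
where $\gamma_H$ runs over the elliptic stable classes in $H(\Q)$ modulo $\fX_\Q$.

\begin{proof}[Proof of Theorem \ref{thm:stab}]
By the choice of $f_\infty$, only $(G,H)$-regular elements $\gamma_H$ with $\R$-elliptic image $\gamma\in G^*(\Q)$ contribute. For these, \eqref{eq:match} and Lemma \ref{lem:product} give
$$SO_{\gamma_H}(f^\fe)=\sum_\delta\langle\obs(\delta),\varkappa\rangle^{-1}e(\delta)\,O_\delta(\phi\phi_\infty).$$
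By \cite[Lem.~9.7]{Kot86} for $G^*$, each pair $(\gamma,\varkappa)$ arises from exactly one class $\fe$, and from exactly $|\mathrm{Out}(\fe)|$ stable classes $\gamma_H$. Proposition \ref{prop:prestab} therefore becomes
$$T(\phi)=\tau_\fX(G)\sum_\fe\frac1{|\mathrm{Out}(\fe)|}\sum_\gamma\frac1{|\Stab(\gamma)|}\sum_{\gamma_H\mapsto\gamma}SO_{\gamma_H}(f^\fe).$$
The map $\gamma_H\mapsto\gamma$ is $\fX_\Q$-equivariant, so the two inner sums equal $\tau_\fX(H)^{-1}\ST^H(f^\fe)$. Since $\fe$ is elliptic, $\tau_\fX(G)/\tau_\fX(H)=\tau(G)/\tau(H)$. This proves the theorem.
\end{proof}

Theorem \ref{thm:main} follows by applying Theorem \ref{thm:stab} to $\phi^{(j)}$ and using Theorem \ref{thm:count}.

\begin{thebibliography}{DHKZ2}
\bibitem[BM]{BM} A. Bertoloni Meli, \emph{Global $B(G)$ with adelic coefficients and transfer factors at non-regular elements}, arXiv:2103.11570.
\bibitem[BMS]{BMS} A. Bertoloni Meli, S. W. Shin, \emph{The stable trace formula for Igusa varieties, II}, arXiv:2205.05462.
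\bibitem[BO]{BO} P. Berthelot, A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[CH]{CH} J. Chi, T. Haines, \emph{On the cohomology of simple Shimura varieties with non quasi-split local groups}, arXiv:2501.12127.
\bibitem[CS]{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem[Del]{Del} P. Deligne, \emph{Vari\'et\'es de Shimura}, Proc. Sympos. Pure Math. 33, part 2 (1979).
\bibitem[DHKZ1]{DHKZ1} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.
\bibitem[DHKZ2]{DHKZ2} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.
\bibitem[DM]{DM} P. Deligne, J. S. Milne, \emph{Tannakian categories}, Lecture Notes in Math. 900 (1982).
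\bibitem[DOR]{DOR} J.-F. Dat, S. Orlik, M. Rapoport, \emph{Period domains over finite and $p$-adic fields}, Cambridge, 2010.
\bibitem[HK]{HK} P. Hamacher, W. Kim, \emph{$l$-adic \'etale cohomology of Shimura varieties of Hodge type with non-trivial coefficients}, Math. Ann. 375 (2019).
\bibitem[HT]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Princeton, 2001.
\bibitem[Kal]{Kal} T. Kaletha, \emph{Supercuspidal $L$-packets via isocrystals}, Amer. J. Math. 136 (2014).
\bibitem[Kim1]{Kim1} D. Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.
\bibitem[Kim2]{Kim2} D. Kim, \emph{Descending finite projective modules from a Novikov ring}, preprint, 2024.
\bibitem[Kis]{Kis} M. Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[KMPS]{KMPS} M. Kisin, K. Madapusi Pera, S. W. Shin, \emph{Honda--Tate theory for Shimura varieties}, Duke Math. J. 171 (2022).
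\bibitem[Kot82]{Kot82} R. Kottwitz, \emph{Rational conjugacy classes in reductive groups}, Duke Math. J. 49 (1982).
\bibitem[Kot86]{Kot86} R. Kottwitz, \emph{Stable trace formula: elliptic singular terms}, Math. Ann. 275 (1986).
\bibitem[Kot88]{Kot88} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[Kot90]{Kot90} R. Kottwitz, \emph{Shimura varieties and $\lambda$-adic representations}, Perspect. Math. 10 (1990).
\bibitem[Kot14]{Kot14} R. Kottwitz, \emph{$B(G)$ for all local and global fields}, arXiv:1401.5728.
\bibitem[KS]{KS} A. Kret, S. W. Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.
\bibitem[KSZ]{KSZ} M. Kisin, S. W. Shin, Y. Zhu, \emph{The stable trace formula for Shimura varieties of abelian type}, arXiv:2110.05381.
\bibitem[Lov]{Lov} T. Lovering, \emph{Integral canonical models for automorphic vector bundles of abelian type}, Algebra Number Theory 11 (2017).
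\bibitem[LR]{LR} R. Langlands, M. Rapoport, \emph{Shimuravariet\"aten und Gerben}, J. Reine Angew. Math. 378 (1987).
\bibitem[LS87]{LS87} R. Langlands, D. Shelstad, \emph{On the definition of transfer factors}, Math. Ann. 278 (1987).
\bibitem[LS90]{LS90} R. Langlands, D. Shelstad, \emph{Descent for transfer factors}, The Grothendieck Festschrift II, 1990.
\bibitem[MC]{MC} S. Mack-Crane, \emph{Counting points on Igusa varieties of Hodge type}, arXiv:2203.01448; joint version with S. W. Shin as cited in \cite{BMS}.
\bibitem[Mil94]{Mil94} J. S. Milne, \emph{Motives over finite fields}, Proc. Sympos. Pure Math. 55, part 1 (1994).
\bibitem[Mil02]{Mil02} J. S. Milne, \emph{Polarizations and Grothendieck's standard conjectures}, Ann. of Math. 155 (2002).
\bibitem[Mil09]{Mil09} J. S. Milne, \emph{Rational Tate classes}, Mosc. Math. J. 9 (2009).
\bibitem[Mil26]{Mil26} J. S. Milne, \emph{On the Hodge, Tate, and standard conjectures for abelian varieties}, arXiv:2612.32557.
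\bibitem[OAI]{OAI} OpenAI, \emph{Milne's rationality conjecture for abelian varieties}, preprint, September 2026, github.com/openai/math.
\bibitem[Sch]{Sch} P. Scholze, \emph{$p$-adic geometry}, Proc. ICM 2018.
\bibitem[Shi09]{Shi09} S. W. Shin, \emph{Counting points on Igusa varieties}, Duke Math. J. 146 (2009).
\bibitem[Shi10]{Shi10} S. W. Shin, \emph{A stable trace formula for Igusa varieties}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[Var]{Var} Y. Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. 17 (2007).
\bibitem[vHS]{vHS} P. van Hoften, J. Sempliner, \emph{On the Piatetski-Shapiro construction for integral models of Shimura varieties}, preprint.
\bibitem[Zha]{Zha} M. Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.
\end{thebibliography}
\end{document}
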